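\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ipos}[theorem]{Hypotheses}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathscr A}
\newcommand{\HH}{\mathscr H}
\newcommand{\LL}{\mathscr L}
\newcommand{\U}{\mathscr U}
\newcommand{\ve}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\ii}{\mathrm i}

\begin{document}
\title[Invariant measures for hypoelliptic operators]{Invariant measures for a class of hypoelliptic operators with unbounded coefficients: anharmonic chains of arbitrary length}
\author{Claude}
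\date{Autonomous unpublished manuscript}

\begin{abstract}
We study perturbations of a degenerate Ornstein-Uhlenbeck operator in $\R^N$ by a superlinear drift which also acts on the variables without diffusion. These operators describe harmonically coupled oscillators with polynomial pinning, in contact with heat baths at arbitrary temperatures. Under a block rank condition, satisfied by chains of any length and by boxes of any dimension, we prove that the associated semigroup has a unique invariant measure. It converges to this measure at a stretched exponential rate, and we determine the optimal exponent. The same results hold for the chain of rotors of any length. For these models with unequal temperatures, existence was known for chains of at most three oscillators or four rotors.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Degenerate elliptic operators with unbounded coefficients arise whenever noise enters a system through a few variables and is carried to the others by the drift. The basic example is the Ornstein-Uhlenbeck operator
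\[
\va\mapsto{\rm Tr}(QD^2\va)+\langle Bx,D\va\rangle,\qquad x\in\R^N,
\]
where $Q\ge0$ is singular and the Kalman rank condition holds. In a suitable basis, this condition says that the blocks of $B$ just below the diagonal have full rank and that the lower ones vanish. The semigroup is then a Gaussian integral. This formula leads to Schauder estimates (Lunardi \cite{L}), and it gives an invariant measure when the spectrum of $B$ lies in the open left half-plane.

Farkas and Lorenzi \cite{FL} kept the block structure, let $Q$ depend on $x$ and added a nonlinear drift. They constructed the semigroup in $C_b(\R^N)$, estimated its derivatives for small times and deduced Schauder estimates. Their nonlinear drift takes values in the range of $Q$, and it has bounded derivatives if $Q$ is constant. The regularity theory has since been carried much further: see \cite{CHM} for drifts acting on all the blocks, and \cite{GIMV,HZ} for measurable coefficients. Far less is known for large times. Once the nonlinearity acts on variables without noise, even the existence of an invariant measure is a difficult question.

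The standard example is the operator
\begin{equation}\label{oper}
\A\va=\sum_{i=1}^n\big(p_iD_{q_i}\va-D_{q_i}H\,D_{p_i}\va\big)+\sum_{b\in\Lambda_0}\gamma_b\big(\tau_bD^2_{p_b}\va-p_bD_{p_b}\va\big),
\end{equation}
where $x=(q,p)\in\R^{2n}$, $\Lambda_0=\{1,n\}$ and
\begin{equation}\label{chain}
H(q,p)=\sum_{i=1}^n\Big(\frac{p_i^2}{2}+U_i(q_i)\Big)+\frac12\sum_{i=1}^{n-1}(q_{i+1}-q_i)^2 .
\end{equation}
It describes a chain of oscillators whose ends are in contact with heat baths at temperatures $\tau_1$ and $\tau_n$. For quadratic $U_i$ it is an Ornstein-Uhlenbeck operator of the above type. If $\tau_1=\tau_n=\tau$, the Gibbs measure $e^{-H/\tau}dx$ is invariant. Otherwise no formula is available, and an invariant measure (a \emph{non-equilibrium steady state}) has to be found before Fourier's law can even be discussed; see \cite{BLR}.

For this and closely related models, existence was proved by Eckmann, Pillet and Rey-Bellet \cite{EPR} and then, in increasing generality, in \cite{EH,RT,Ca,CEHR}. All these papers require the coupling to grow at least as fast as the pinning. This excludes \eqref{chain} as soon as the $U_i$ have degree larger than two, and in particular it excludes the $\phi^4$ chain, $U_i(s)=s^4/4$.

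Hairer and Mattingly \cite{HM} studied \eqref{chain} with $U_i(s)=|s|^{2k}/2k$. They proved existence for $n=3$ and $k>3/2$, showed that longer chains lose the spectral gap, and predicted the rate at which a single excited oscillator loses its energy. The same difficulty occurs for chains of rotors. There, existence was proved for $n=3$ by Cuneo, Eckmann and Poquet \cite{CEP} and for $n=4$ by Cuneo and Eckmann \cite{CE}; see also \cite{CP}. To our knowledge, the problem has remained open for all longer chains of either kind.

In this paper we solve it for every $n$. Suppose that the $U_i$ are polynomials of degree $2k\ge4$ with positive leading coefficients, let $r\ge1$ be the largest distance of a site from the baths, and put
\begin{equation}\label{sigma}
\sigma=2r\,\frac{k-1}{k}.
\end{equation}
We prove (Theorem \ref{main:1}) that, for arbitrary temperatures, the semigroup $\{T(t)\}$ associated with $\A$ has a unique invariant measure $\mu$, that $e^{\theta H}$ is $\mu$-integrable for $\theta<1/\max_b\tau_b$, and that
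\begin{equation}\label{rate}
\Big|(T(t)f)(x)-\int f\,d\mu\Big|\le Ce^{\theta H(x)}e^{-ct^{1/\sigma}}\|f\|_\infty,\qquad t>0,\ f\in C_b(\R^N),
\end{equation}
for every $\theta>0$. The exponent $1/\sigma$ cannot be increased (Theorem \ref{main:2}), in agreement with the prediction in \cite{HM}. The chain may be replaced by any network whose harmonic coupling satisfies the block rank condition of \cite{FL}, for instance a box in $\Z^3$ with baths on two opposite faces. For the chain of rotors we obtain the same conclusions with $\sigma=2r$ (Theorem \ref{main:3}). We do not treat oscillators with anharmonic coupling or with non-polynomial pinning.

The obstacle is that a very energetic oscillator moves so fast that it almost decouples from its neighbors. It loses energy at a rate which can be a large negative power of $H$, whereas the baths exchange energy with the rest of the chain at a rate of order one. Moreover, several fast oscillators may be in resonance. Our proof makes no attempt to control the slow or the resonant degrees of freedom. For each frequency vector $\Om$ in a suitable family we construct an approximate first integral $F_\Om$ which ignores them, and we show that the baths make it decrease. The fast oscillator closest to the baths gives the main contribution, and the rank condition prevents cancellations. By convexity, $F_\Om$ is close to $H$ where the frequencies are close to $\Om$, and it is smaller elsewhere. Therefore the exponentials of these functions can simply be added, and their sum is a Lyapunov function.

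Building Lyapunov functions by averaging is the method of \cite{HM,CEP,CE}, and the response of a damped end to a distant fast site was computed through normal forms in \cite{CEW}. Covering the frequency space by resonant zones and exploiting convexity are ideas of Nekhoroshev \cite{Ne} and Lochak \cite{Lo}. Resonant zones were used for chains by De Roeck and Huveneers \cite{DH}.

Section \ref{sect:prelim} contains the hypotheses and some preliminary material. The functions $F_\Om$ are constructed in Section \ref{sect:est}, which is the core of the paper, and they are glued together in Section \ref{sect:lyap}. The results on the semigroup are stated and proved in Section \ref{sect:main}, and rotors are treated in Section \ref{sect:rot}. The proofs of three auxiliary lemmas are deferred to Appendix \ref{sect:tec}.

\section{Main assumptions and preliminaries}\label{sect:prelim}

\subsection{Hypotheses}
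Up to the end of Section \ref{sect:main}, $N=2n$ and $\A$ is the operator \eqref{oper} with
\[
H(q,p)=\sum_{i=1}^n\Big(\frac{p_i^2}{2}+U_i(q_i)\Big)+\frac12\langle Mq,q\rangle ,
\]
under the following assumptions.

\begin{ipos}\label{ipos}
\leavevmode
\begin{enumerate}[\rm(i)]
\item Each $U_i$ is a polynomial of degree $2k\ge4$ with leading coefficient $\ell_i>0$.
\item $M$ is a real symmetric matrix. The set $\{1,\ldots,n\}$ is the disjoint union of non-empty layers $\Lambda_0,\ldots,\Lambda_r$, with $r\ge1$, and the corresponding blocks of $M$ satisfy
\[
M_{l,l'}=0\quad\mbox{if }|l-l'|\ge2,\qquad {\rm rank}\,M_{l,l-1}=\#\Lambda_l\quad(l=1,\ldots,r).
\]
\item $\gamma_b>0$ and $\tau_b>0$ for every $b\in\Lambda_0$.
\end{enumerate}
\end{ipos}

We set $\tau_*=\max_b\tau_b$ and define $\sigma\ge1$ by \eqref{sigma}. Adding a constant, we may assume that $H\ge1$.

\begin{rem}
(i) Order the variables layer by layer, with the momenta before the positions. The subdiagonal blocks of the linear part of the drift are then $I,-M_{1,0},I,-M_{2,1},\ldots$. Thus Hypothesis \ref{ipos}(ii) is the block condition of \cite{FL}.

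(ii) Let $M$ be the Laplacian of the product of the path $\{1,\ldots,L\}$, $L\ge3$, with any finite graph $G$. Hypothesis \ref{ipos}(ii) holds with $\Lambda_l=\{l+1,L-l\}\times G$ and $r=\lceil L/2\rceil-1$. If $G$ is a point, we recover \eqref{chain}.
\end{rem}

\subsection{General notation}
The Poisson bracket is $\{f,g\}=\sum_i(D_{p_i}fD_{q_i}g-D_{q_i}fD_{p_i}g)$. Thus the first sum in \eqref{oper} is $\{H,\va\}$, and $D_{p_b}f=\{f,q_b\}$. For $v\in\R^n$, $v_{(l)}$ is the restriction of $v$ to $\Lambda_l$. We write $\T=\R/2\pi\Z$, and $e_i$ are the vectors of the Euclidean basis. The index $b$ always runs over $\Lambda_0$. Positive constants $c,C$ may change from one occurrence to the next, but they never depend on the energy $E$ or on the vector $\Om$ introduced below.

\subsection{The semigroup}
The operator $\A$ generates the diffusion $Z_t=(q(t),p(t))$ defined by
\[
dq=p\,dt,\qquad dp=-D_qH\,dt+\sum_be_b\big(-\gamma_bp_b\,dt+\sqrt{2\gamma_b\tau_b}\,dB_b\big),
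\]
where the $B_b$ are independent Brownian motions. It does not explode, because $\A H\le\sum_b\gamma_b\tau_b$. We denote its transition probabilities by $P(t,x,\cdot)$ and set $(T(t)f)(x)=\int f(y)P(t,x,dy)$. An \emph{invariant measure} is a probability measure $\mu$ such that $\int T(t)f\,d\mu=\int f\,d\mu$ for all $t>0$ and $f\in C_b(\R^N)$. The next lemma is standard, and we prove it in Appendix \ref{sect:tec}.

\begin{lemma}\label{lem:petite}
The operator $\A$ satisfies the parabolic H\"ormander condition. Moreover, there are a non-zero measure $\mu_0$ and a continuous function $\psi>0$ such that $\sum_{j\ge1}2^{-j}P(j+1,x,\cdot)\ge\psi(x)\mu_0$ for every $x$.
\end{lemma}

In the language of Markov processes, the time-one chain is irreducible and compact sets are petite. Under these two conditions the following known result applies.

\begin{prop}\label{prop:harris}
Let $\sigma\ge1$, and let $\Phi\ge1$ be a smooth function which tends to $+\infty$ at infinity. Suppose that $\A\Phi\le-c\,\Phi(1+\log\Phi)^{1-\sigma}$ outside a compact set. Then there is a unique invariant measure $\mu$, the function $\Phi(1+\log\Phi)^{1-\sigma}$ is $\mu$-integrable, and, for some $c',C>0$,
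\[
\|P(t,x,\cdot)-\mu\|_{TV}\le C\Phi(x)e^{-c't^{1/\sigma}}\qquad\mbox{for all $t>0$ and all $x$}.
\]
\end{prop}

For $\sigma=1$ see \cite[Theorems 4.2 and 6.1]{MT}. For $\sigma>1$ see \cite[Section 3]{DFG}, where one takes the concave rate function $s\mapsto cs(C+\log s)^{1-\sigma}$ with $C$ large.

\subsection{Scaling and frequencies}\label{sub:scaling}
For $E\ge1$ we set
\[
\eta=E^{-\frac1{2k}},\qquad \ve=\eta^{k-1},\qquad \Delta_E(q,p)=(\eta^{-1}q,E^{1/2}p).
\]
Note that $\ve^{4r}=E^{-\sigma}$. The rescaled Hamiltonian is
\[
H_E=E^{-1}H\circ\Delta_E=\sum_i\Big(\frac{p_i^2}2+U_{i,E}(q_i)\Big)+\frac{\ve^2}2\langle Mq,q\rangle,
\]
where the polynomial $U_{i,E}(s)-\ell_is^{2k}$ has coefficients bounded by $C\eta$. Moreover, $(\A\va)\circ\Delta_E=\ve^{-1}\A_E(\va\circ\Delta_E)$, with
\[
\A_Ef=\{H_E,f\}+\ve\sum_b\gamma_b\big(E^{-1}\tau_bD_{p_b}^2f-p_bD_{p_b}f\big).
\]
Given $\theta\in\,]0,1/\tau_*[$, we put $\HH(f)=\A_Ef+\ve\theta\sum_b\gamma_b\tau_b(D_{p_b}f)^2$. Then
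\begin{equation}\label{expo}
\Psi=e^{\theta Ef}\circ\Delta_E^{-1}\quad\Longrightarrow\quad\A\Psi=\theta E\ve^{-1}\big(\HH(f)\circ\Delta_E^{-1}\big)\Psi .
\end{equation}

As $E\to+\infty$, $H_E$ tends to $\sum_ih_i$, where $h_i=p_i^2/2+\ell_iq_i^{2k}$. Let $(I_i,\phi_i)\in\,]0,+\infty[\,\times\T$ be action-angle variables for $h_i$ in $\R^2\setminus\{0\}$, with $\{I_i,\phi_i\}=1$ and with $\phi_i=0$ where $q_i$ is maximal on its orbit. By homogeneity,
\[
h_i=c_iI_i^{\frac{2k}{k+1}},\qquad q_i=I_i^{\frac1{k+1}}Q_i(\phi_i),\qquad p_i=I_i^{\frac k{k+1}}P_i(\phi_i),
\]
where $Q_i$ and $P_i$ are smooth. The function $Q_i$ is even and strictly decreasing in $[0,\pi]$. Hence its first Fourier coefficient, which equals $-\pi^{-1}\int_0^\pi Q_i'(s)\sin s\,ds$, is positive. We regard $h_i$ also as a convex function of $I_i\ge0$. The frequency $\omega_i=h_i'(I_i)$ is a constant multiple of $I_i^{(k-1)/(k+1)}$, and the vector $\omega=(\omega_1,\ldots,\omega_n)$ satisfies $\omega\circ\Delta_E=\ve^{-1}\omega$.

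For $\Om\in[0,+\infty[^n$ with $|\Om|\le3$, define $I_i^*$ by $h_i'(I_i^*)=\Om_i$, and set
\[
J_\Om=\sum_i\big(h_i(I_i^*)+\Om_i(I_i-I_i^*)\big),\qquad S_\Om=\sum_ih_i-J_\Om .
\]
Each site gives a non-negative contribution to $S_\Om$, and this contribution is $h_i$ if $\Om_i=0$. Since $h_i'$ is increasing and $h_i''$ is bounded away from zero on bounded intervals,
\begin{equation}\label{convex}
S_\Om\le C|\omega-\Om|\quad\mbox{if }|\omega|\le3,\qquad |I-I^*|^2\le CS_\Om\quad\mbox{if }S_\Om\le1.
\end{equation}

We now fix the scales. Put $m=4k(4r+5)$, $a_*=1/(8km)$ and $K=E^{a_*/(n(4m)^n)}$. With each $a\in\,]0,a_*]$ we associate
\[
\kappa=E^{-a},\qquad\lambda=\kappa^{4r+5},\qquad\delta=\lambda^{4k}=\kappa^m,\qquad\beta=\ve^2\kappa^{-2}.
\]
Here $\kappa$ will bound the small divisors from below, $\lambda$ and $\delta$ will measure the size of a zone, and $\beta$ will bound the attenuation of a fast oscillation from one layer to the next. We will often use that
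\begin{equation}\label{scales}
E^{-1/2}\le\ve\le\eta\le\delta^4\le\lambda^{32}.
\end{equation}

\begin{definition}
A vector $\Om\in[0,+\infty[^n$ with $1/2\le|\Om|\le3$ is \emph{$a$-admissible} (at energy $E$) if every $\nu\in\Z^n$ with $|\nu|\le K$ satisfies either $\langle\nu,\Om\rangle=0$ or $|\langle\nu,\Om\rangle|\ge\kappa$. An index $i$ is \emph{fast} if $\Om_i\neq0$, and \emph{slow} otherwise. The \emph{depth} $d\in\{0,\ldots,r\}$ of $\Om$ is the least $l$ such that $\Lambda_l$ contains a fast index.
\end{definition}

Every frequency vector is much closer to some admissible vector than the size of the divisors of the latter. This is the content of the next lemma, which is proved in Appendix \ref{sect:tec}.

\begin{lemma}\label{lem:cover}
For large $E$ there is a set $\mathscr N_E$ of at most $CE^n$ pairs $(\Om,a)$, with $a\in\{a_*(4m)^{-j}:0\le j\le n\}$ and $\Om$ $a$-admissible, which has the following property. For every $\omega\in[0,+\infty[^n$ with $1\le|\omega|\le2$, some pair in $\mathscr N_E$ satisfies $|\omega-\Om|\le2\delta^2$.
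\end{lemma}

\section{Uniform estimates in a resonant zone}\label{sect:est}

This section is devoted to the following result.

\begin{theorem}\label{thm:local}
Fix $\theta\in\,]0,1/\tau_*[$ and $a\in\,]0,a_*]$. There are $c,C,E_0>0$ such that, for every $E\ge E_0$ and every $a$-admissible $\Om$ of depth $d$, there is a smooth function $F=F_\Om$, defined in a neighborhood of $\{S_\Om\le3\delta\}$, which satisfies
\begin{gather}
|F-H_E+S_\Om|\le C\delta^2,\qquad|D_{p_b}F|\le C\beta^d,\qquad|\HH(F)|\le C\ve\beta^{2d},\label{local:1}\\
\HH(F)\le-c\,\ve^{4r+1}.\label{local:2}
\end{gather}
\end{theorem}

The proof requires suitable coordinates and two lemmas. Throughout the section $E$ is large, and we write $J$ and $S$ for $J_\Om$ and $S_\Om$.

\subsubsection*{Local coordinates}
If $i$ is fast, then $\Om_i\ge\kappa$, so that $I_i^*\ge c\kappa^3$. As coordinates we take the angles $\phi=(\phi_i)_{i\ {\rm fast}}$ and the vector $y$ with entries
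\[
\lambda^{-3}(I_i-I_i^*)\quad(i\mbox{ fast}),\qquad\lambda^{-1}q_i,\ \ \lambda^{-2}p_i\quad(i\mbox{ slow}).
\]
Let $\U_s=\{|y|<s\}$ for $s\le3$. By \eqref{convex}, and since $h_i\le S$ for slow $i$, the set $\{S\le3\delta\}$ is contained in $\{|y|\le C\lambda\}\subset\U_1$.

We write $f=O(t)$ on $\U_s$ if $f$ and each of its derivatives with respect to $(y,\phi)$ are bounded by a constant times $t$. The constant may depend on the order of the derivative, but not on $E$ or $\Om$. In these coordinates the Poisson bracket is $\lambda^{-3}$ times a bracket with fixed constant coefficients. Hence
\[
f=O(t),\ g=O(t')\quad\Longrightarrow\quad fg=O(tt'),\quad\{f,g\}=O(\lambda^{-3}tt').
\]
On $\U_3$ the functions $q_i$, $p_i$ and $J$ are $O(1)$, because $\lambda^3$ is much smaller than $I_i^*$ for fast $i$. For slow $i$ we have $q_i=O(\lambda)$. Moreover,
\begin{equation}\label{split}
H_E=J+S+O(\eta),\qquad S=O(\lambda^4).
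\end{equation}
Indeed, a slow site contributes $O(\lambda^4+\lambda^{2k})$ to $S$, and a fast one contributes $O(\lambda^6\kappa^{-3})$. Neither $J$ nor $S$ depends on $\phi$.

\subsubsection*{Averaging}
The operator $X=\{J,\cdot\}=\sum_i\Om_iD_{\phi_i}$ maps $O(t)$ into $O(t)$. Expand functions in Fourier series, $f=\sum_\nu f_\nu(y)e^{\ii\langle\nu,\phi\rangle}$. Let $V$ be the linear span of those modes $\nu$ with $|\nu|\le K$ and $\langle\nu,\Om\rangle=0$. We define
\[
\Pi f=\sum_{\nu\in V}f_\nu e^{\ii\langle\nu,\phi\rangle},\qquad
\Gamma f=\sum_{\nu\notin V,\ |\nu|\le K}\frac{f_\nu}{\ii\langle\nu,\Om\rangle}e^{\ii\langle\nu,\phi\rangle},
\]
and we call $f$ \emph{invariant} if $\Pi f=f$. The operator $\Pi$ is the average over a closed group of translations in $\phi$, and these translations preserve the Poisson bracket. Therefore $\Pi$ maps $O(t)$ into $O(t)$, $|\Pi f|^2\le\Pi(|f|^2)$, and
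\[
\Pi(fg)=f\,\Pi g,\qquad\Pi\{f,g\}=\{f,\Pi g\}\qquad\mbox{if $f$ is invariant}.
\]
Also $X\Pi=\Pi X=\Pi\Gamma=0$. If $f=O(t)$, admissibility and the decay of the Fourier coefficients give, for every fixed $j$,
\begin{equation}\label{homol}
\Gamma f=O(t/\kappa),\qquad X\Gamma f=f-\Pi f+O(tK^{-j}),\qquad\Gamma^2X^2f=f-\Pi f+O(tK^{-j}).
\end{equation}
Since $K$ is a positive power of $E$, the factor $K^{-j}$ can be made smaller than any given power of $E$. Errors of size $\rho=E^{-2r-2}$ will be harmless, because \eqref{scales} gives $\rho\le\ve\lambda\beta^{2r}$.

\begin{lemma}\label{lem:nf}
There is a smooth embedding $\Xi:\U_2\to\U_3$ which preserves the Poisson bracket, has image containing $\U_1$, and differs from the identity by $O(\eta^{1/2})$ in the coordinates $(y,\phi)$, such that
\[
H_E\circ\Xi=J+R+O(\lambda^3\rho),\qquad\mbox{where $R=O(\lambda^4)$ is invariant}.
\]
\end{lemma}

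\begin{proof}
Suppose that on some $\U_s$ we have a Hamiltonian $H'=J+R+G$, where $R=O(\lambda^4)$ is invariant and $G=O(t)$ with $t\le\eta$. By \eqref{split}, this is the case for $H_E$, with $R=S$ and $t=\eta$. Let $w=\Gamma G$. The vector field $\{w,\cdot\}$ has coefficients $O(t\kappa^{-1}\lambda^{-3})=O(\eta^{1/2})$. Its flow $\Xi_z$ is therefore defined for $|z|\le1$ on any slightly smaller $\U_{s'}$, and
\[
H'\circ\Xi_1=H'+\{w,H'\}+\int_0^1(1-z)\{w,\{w,H'\}\}\circ\Xi_z\,dz .
\]
By \eqref{homol}, $\{w,J\}=-Xw=-G+\Pi G+O(t\lambda)$. Further, $\{w,R+G\}=O(t\lambda/\kappa)$. In particular $\{w,H'\}=O(t)$, so that the integral is $O(t^2\kappa^{-1}\lambda^{-3})=O(t\lambda/\kappa)$. We obtain
\[
H'\circ\Xi_1=J+(R+\Pi G)+O(t\lambda/\kappa).
\]
As $\lambda/\kappa\le E^{-a}$, a number of steps independent of $E$ and $\Om$ makes the remainder $O(\lambda^3\rho)$. The composition of the corresponding maps has all the required properties.
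\end{proof}

From now on we work on $\U_2$. We set $\tilde H=H_E\circ\Xi$, $\tilde q_i=q_i\circ\Xi$ and $\tilde p_i=p_i\circ\Xi$, and
\[
\bar q_i=\Pi\tilde q_i,\qquad\bar p_i=\Pi\tilde p_i,\qquad u_i=\tilde q_i-\bar q_i,\qquad g_b=\{J,\tilde q_b\}=Xu_b .
\]
Thus $u_i$ is the oscillating part of the $i^{\rm th}$ position. The operator $Y=\{J+R,\cdot\}$ commutes with $\Pi$, and
\begin{equation}\label{XY}
f=O(t)\quad\Longrightarrow\quad Yf=Xf+O(\lambda t),\quad\{\tilde H,f\}=Yf+O(\rho t).
\end{equation}
The next lemma measures how much of the fast motion reaches the baths.

\begin{lemma}\label{lem:depth}
For every $b\in\Lambda_0$,
\begin{equation}\label{upper}
u_b=O(\beta^d),\qquad\tilde p_b-\bar p_b=g_b+O(\lambda\beta^d).
\end{equation}
Moreover, $\sum_b\Pi(g_b^2)\ge c\,\ve^{4d}$ if $d\ge1$, and $\sum_b\Pi(g_b^2)\ge c\,\kappa^4$ if $d=0$.
\end{lemma}

\begin{proof}
{\em Step 1.} Since $\Xi$ preserves brackets, Hamilton's equations read
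\[
\{\tilde H,\tilde q_i\}=\tilde p_i,\qquad\{\tilde H,\tilde p_i\}=-U_{i,E}'(\tilde q_i)-\ve^2(M\tilde q)_i .
\]
We use \eqref{XY} and apply $1-\Pi$. As $U'_{i,E}(\bar q_i)$ is invariant, we get
\begin{gather}
\tilde p_i-\bar p_i=Yu_i+O(\rho),\label{mom}\\
Y^2u_i=-(1-\Pi)\big(U_{i,E}'(\bar q_i+u_i)-U_{i,E}'(\bar q_i)\big)-\ve^2(Mu)_i+O(\rho).\notag
\end{gather}
If $i$ is slow, then $\bar q_i$ and $u_i$ are $O(\lambda)$, whence $U''_{i,E}(\bar q_i+zu_i)=O(\lambda)$ for $z\in[0,1]$. Consequently,
\begin{equation}\label{slow}
i\mbox{ slow},\ \ u_i=O(t)\quad\Longrightarrow\quad X^2u_i=-\ve^2(Mu)_i+O(\lambda t+\rho).
\end{equation}

{\em Step 2.} We claim that, for $j=0,\ldots,d$,
\begin{equation}\label{layers}
u_{(l)}=O(\beta^j)\qquad\mbox{whenever }l\le d-j .
\end{equation}
This is clear for $j=0$. Assume it for some $j<d$, and take $i\in\Lambda_l$ with $l\le d-j-1$. Then $i$ is slow, and $(Mu)_i=O(\beta^j)$ by Hypothesis \ref{ipos}(ii). Apply $\Gamma^2$ to \eqref{slow}. By \eqref{homol}, and since $\lambda\kappa^{-2}\le\kappa$, the bound $u_i=O(t)$ implies $u_i=O(\beta^{j+1}+\kappa t)$. Starting from $t=1$, a fixed number of repetitions gives $u_i=O(\beta^{j+1})$. This proves \eqref{layers}. Together with \eqref{mom} and \eqref{XY}, it yields \eqref{upper}.

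{\em Step 3.} By \eqref{slow} and \eqref{layers}, and since $\ve^2\le\lambda$,
\[
X^2u_{(l)}=-\ve^2M_{l,l+1}u_{(l+1)}+O(\lambda\beta^{d-l}),\qquad l<d .
\]
Combining these identities, we find
\[
X^{2d}u_{(0)}=(-\ve^2)^dM_{0,1}\cdots M_{d-1,d}\,u_{(d)}+O(\lambda\beta^d),
\]
where the product is the identity if $d=0$. Each matrix $M_{l-1,l}=M_{l,l-1}^*$ is injective. Fix a fast index $j\in\Lambda_d$. There is then a vector $\xi$, depending only on $M$ and $j$, such that $f=\langle\xi,u_{(0)}\rangle$ satisfies
\begin{equation}\label{lead}
X^{2d}f=(-\ve^2)^du_j+O(\lambda\beta^d).
\end{equation}

For a function $v$, put $\hat v=\Pi(e^{-\ii\phi_j}v)$. From $\Pi X=0$ we get $\widehat{Xv}=\ii\Om_j\hat v$. No non-zero multiple of $e_j$ belongs to $V$, because $\Om_j\ne0$. Hence $\hat v=0$ for invariant $v$, and $\hat q_j$ is the first Fourier coefficient of $q_j$. Therefore
\[
|\hat u_j|\ge cI_j^{\frac1{k+1}}-C\eta^{1/2}\ge c\,\Om_j^{\frac1{k-1}}-C\eta^{1/2}\ge c\,\Om_j ,
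\]
where we have used that $\kappa\le\Om_j\le3$. Since $\lambda\beta^d\le\kappa^2\ve^{2d}$, formula \eqref{lead} gives $\Om_j^{2d}|\hat f|\ge c\,\ve^{2d}\Om_j$. It follows that
\[
|\xi|^2\sum_b\Pi(g_b^2)\ge\Pi\big((Xf)^2\big)\ge\big|\widehat{Xf}\big|^2=\Om_j^2|\hat f|^2\ge c\,\ve^{4d}\Om_j^{4-4d}.
\]
Using again that $\kappa\le\Om_j\le3$, we obtain the two lower bounds.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:local}$]
After the change of variables $\Xi$, the operators $\A_E$ and $\HH$ become
\begin{align*}
\tilde\A f&=\{\tilde H,f\}+\ve\sum_b\gamma_b\big(E^{-1}\tau_b\{\{f,\tilde q_b\},\tilde q_b\}-\tilde p_b\{f,\tilde q_b\}\big),\\
\tilde\HH(f)&=\tilde\A f+\ve\theta\sum_b\gamma_b\tau_b\{f,\tilde q_b\}^2 .
\end{align*}
We first compute the average of $\tilde\HH(J)$, and then we remove its oscillating part.

{\em Step 1.} Since $\{\tilde H,J\}=-X\tilde H=O(\rho)$,
\[
\tilde\HH(J)=\ve\sum_b\gamma_b\big(E^{-1}\tau_b\{g_b,\tilde q_b\}-\tilde p_bg_b+\theta\tau_bg_b^2\big)+O(\rho).
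\]
By \eqref{upper}, $g_b=O(\beta^d)$, and so $\tilde\HH(J)=O(\ve\beta^d)$. As $\Pi g_b=0$, the invariant parts of $\tilde q_b$ and $\tilde p_b$ do not contribute to the average. Namely,
\begin{align*}
\Pi\{g_b,\tilde q_b\}&=\Pi\{g_b,u_b\}=O(\lambda^{-3}\beta^{2d}),\\
\Pi(\tilde p_bg_b)&=\Pi\big((\tilde p_b-\bar p_b)g_b\big)=\Pi(g_b^2)+O(\lambda\beta^{2d}).
\end{align*}
Since $E^{-1}\lambda^{-3}\le\lambda$, we conclude that
\begin{equation}\label{average}
\Pi\tilde\HH(J)=-\ve\sum_b\gamma_b(1-\theta\tau_b)\Pi(g_b^2)+O(\ve\lambda\beta^{2d}).
\end{equation}

{\em Step 2.} Let $\LL$ be the operator obtained from $\tilde\A$ by replacing $\tilde H$, $\tilde q_b$, $\tilde p_b$ with $J+R$, $\bar q_b$, $\bar p_b$. It commutes with $\Pi$. By \eqref{scales}, \eqref{XY} and \eqref{upper},
\begin{equation}\label{LX}
f=O(t)\quad\Longrightarrow\quad(\LL-X)f=O(\lambda t),\quad(\tilde\A-\LL)f=O(\ve\lambda^{-3}\beta^dt).
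\end{equation}
Define $\chi_0=-\Gamma\tilde\HH(J)$ and $\chi_{j+1}=-\Gamma(\LL-X)\chi_j$. Then
\[
\chi_j=O\big(\ve\beta^d\kappa^{-1}(\lambda/\kappa)^j\big),\qquad\Pi\chi_j=\Pi(\LL-X)\chi_j=0 .
\]
Thus \eqref{homol} gives $X\chi_0=-(1-\Pi)\tilde\HH(J)+O(\rho)$ and $X\chi_{j+1}=-(\LL-X)\chi_j+O(\rho)$. If $\chi$ is the sum of a sufficiently large, but fixed, number of these functions, then
\[
\chi=O(\ve\beta^d/\kappa),\qquad\LL\chi=-(1-\Pi)\tilde\HH(J)+O(\rho).
\]

{\em Step 3.} Since $\ve\kappa^{-1}\lambda^{-3}\le\lambda$, we have $\{\chi,\tilde q_b\}=O(\lambda\beta^d)$ and, by \eqref{LX}, $(\tilde\A-\LL)\chi=O(\ve\lambda\beta^{2d})$. Hence, by \eqref{average},
\begin{align}
\tilde\HH(J+\chi)&=\tilde\HH(J)+\LL\chi+(\tilde\A-\LL)\chi+\ve\theta\sum_b\gamma_b\tau_b\big(2g_b+\{\chi,\tilde q_b\}\big)\{\chi,\tilde q_b\}\notag\\
&=-\ve\sum_b\gamma_b(1-\theta\tau_b)\Pi(g_b^2)+O(\ve\lambda\beta^{2d}).\label{final}
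\end{align}
We set $F=(J+\chi)\circ\Xi^{-1}$ on $\U_1$. Then $|F-J|\le C\eta^{1/2}\le C\delta^2$, and \eqref{split} gives the first estimate in \eqref{local:1}. The second one follows from $(D_{p_b}F)\circ\Xi=g_b+\{\chi,\tilde q_b\}$, and the third one from \eqref{final}.

Finally, $\lambda\beta^{2d}\le\kappa^5\ve^{4d}$ and $\theta\tau_b<1$. By Lemma \ref{lem:depth}, the sum in \eqref{final} dominates the error. Therefore $\HH(F)\le-c\,\ve^{4d+1}$ if $d\ge1$, and $\HH(F)\le-c\,\ve\kappa^4$ if $d=0$. Both bounds imply \eqref{local:2}.
\end{proof}

\section{Construction of the Lyapunov function}\label{sect:lyap}

We now add up the exponentials of the functions $F_\Om$. Each of them has to be cut off at the boundary of its zone. The point is that there it is negligible with respect to some other term of the sum.

\begin{theorem}\label{thm:lyap}
For every $\theta\in\,]0,1/\tau_*[$ there are a smooth function $\Phi\ge1$ and constants $c,C>0$, $\alpha\in\,]0,1[$ such that, outside a compact set,
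\[
e^{\theta H}\le\Phi\le e^{\theta H+CH^{1-\alpha}},\qquad\A\Phi\le-cH^{1-\sigma}\Phi .
\]
\end{theorem}

\begin{proof}
Let $E$ run over the energies for which $\ve=2^{-j}$, with $j\ge j_0$ an integer. We take $j_0$ so large that Lemma \ref{lem:cover} applies, and that Theorem \ref{thm:local} applies to each of the $n+1$ values of $a$ in that lemma. Fix a smooth function $\zeta:\R\to[0,1]$ which equals $1$ in $]-\infty,2]$ and $0$ in $[3,+\infty[$. For $(\Om,a)\in\mathscr N_E$, put
\[
\Psi_{E,\Om,a}=e^{\theta E(F_\Om+\delta)}\circ\Delta_E^{-1},\qquad\zeta_{E,\Om,a}=\zeta(S_\Om/\delta)\circ\Delta_E^{-1},
\]
and define
\[
\Phi=1+\sum_E\sum_{(\Om,a)\in\mathscr N_E}\zeta_{E,\Om,a}\Psi_{E,\Om,a}.
\]
We drop the subscripts of $\zeta$ and $\Psi$. Each term is smooth. On its support $cE\le H\le CE$, because $1/2\le|\Om|\le3$. Hence the sum is locally finite, and at most $CH(x)^n$ terms are non-zero near a point $x$. By \eqref{local:1}, on the support of $\zeta$,
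\begin{equation}\label{logPsi}
\big|\log\Psi-\theta H-\theta E(\delta-S_\Om\circ\Delta_E^{-1})\big|\le CE\delta^2 .
\end{equation}

{\em Step 1.} We estimate $\Phi$. All the numbers $\delta$ satisfy $\delta\le E^{-\alpha}$, with $\alpha=ma_*(4m)^{-n}$. The upper bound thus follows from \eqref{logPsi}.

For $|x|$ large, choose $E$ such that $1\le|\omega(\Delta_E^{-1}x)|\le2$. By Lemma \ref{lem:cover} and \eqref{convex}, some pair in $\mathscr N_E$ satisfies $S_\Om(\Delta_E^{-1}x)\le C\delta^2$. For this pair $\zeta(x)=1$ and $\log\Psi(x)\ge\theta H(x)+\theta E\delta/2$. Since $E\delta\ge E^{1/2}$ by \eqref{scales}, we obtain
\begin{equation}\label{gain}
\Phi\ge e^{\theta H+cH^{1/2}}\qquad\mbox{outside a compact set}.
\end{equation}

{\em Step 2.} We estimate $\A\Phi$. For each term,
\[
\A(\zeta\Psi)=\zeta\A\Psi+\Psi\A\zeta+2\sum_b\gamma_b\tau_bD_{p_b}\zeta\,D_{p_b}\Psi .
\]
By \eqref{expo} and \eqref{local:2}, $\zeta\A\Psi\le-cE\ve^{4r}\zeta\Psi\le-cH^{1-\sigma}\zeta\Psi$. The other two terms vanish unless $2\delta\le S_\Om\circ\Delta_E^{-1}\le3\delta$. There \eqref{logPsi} gives $\Psi\le e^{\theta H}$. Moreover, $\A\zeta$, $D_{p_b}\zeta$ and $D_{p_b}\log\Psi$ are bounded by a fixed power of $E$, by \eqref{split} and \eqref{local:1}. Summing over all the terms, we get
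\[
\A\Phi\le-cH^{1-\sigma}(\Phi-1)+CH^Ce^{\theta H}.
\]
By \eqref{gain}, the last term is negligible with respect to $H^{1-\sigma}\Phi$ as $|x|\to+\infty$.
\end{proof}

\section{The invariant measure and the rate of convergence}\label{sect:main}

We can now state the main results for the operators which satisfy Hypotheses \ref{ipos}. Recall that $\sigma=2r(k-1)/k$.

\begin{theorem}\label{main:1}
The semigroup $\{T(t)\}$ has a unique invariant measure $\mu$. This measure has a smooth density, and $\int e^{\theta H}d\mu<+\infty$ for every $\theta<1/\tau_*$. For every $\theta>0$ there are $c,C>0$ such that \eqref{rate} holds for all $x$, $t$ and $f$.
\end{theorem}

\begin{theorem}\label{main:2}
Let $0<\sigma'<\sigma$. There are $c,C>0$ and points $x_E$ with $H(x_E)\le CE$ such that the process starting at $x_E$ satisfies
\[
\mathbb P\big(H(Z_t)\ge cE\mbox{ for all }t\le E^{\sigma'}\big)\to1\qquad\mbox{as }E\to+\infty .
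\]
Consequently, \eqref{rate} is false, for any choice of $\theta$, $c$ and $C$, if $1/\sigma$ is replaced by a larger exponent.
\end{theorem}

The range $\theta<1/\tau_*$ cannot be enlarged in general, as the case of equal temperatures shows. For the $\phi^4$ chain with $n\ge3$ oscillators, the optimal exponent is $1/\sigma=1/(\lceil n/2\rceil-1)$.

\begin{proof}[Proof of Theorem $\ref{main:1}$]
Let $\Phi$ be given by Theorem \ref{thm:lyap}. The functions $\log\Phi$ and $H$ are comparable at infinity, so that Proposition \ref{prop:harris} applies. It gives existence, uniqueness, and the integrability of $H^{1-\sigma}e^{\theta H}$. Since $\theta<1/\tau_*$ is arbitrary, the moment bound follows.

Given $\theta>0$, we use Theorem \ref{thm:lyap} with a parameter smaller than both $\theta$ and $1/\tau_*$. Then $\Phi\le Ce^{\theta H}$, and Proposition \ref{prop:harris} yields \eqref{rate}. Finally, $\A^*\mu=0$ in the sense of distributions, so that $\mu$ has a smooth density by H\"ormander's theorem \cite{Ho}.
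\end{proof}

\begin{proof}[Proof of Theorem $\ref{main:2}$]
Fix $\theta\in\,]0,1/\tau_*[$, and let $\Phi$ and $\alpha$ be as in Theorem \ref{thm:lyap}. Choose $a\le a_*$ such that $ma<\alpha$ and $(m+4r+1)a\le\sigma-\sigma'$. With $t_E=E^{\sigma'}$, these conditions give
\[
E^{-\alpha}=o(\delta),\qquad t_E\beta^{2r}\le\delta\kappa .
\]
Take $j\in\Lambda_r$ and $\Om=e_j$. This vector is $a$-admissible and has depth $r$. Let $F$ be given by Theorem \ref{thm:local}. Fix $\bar x$ with $S_\Om(\bar x)=0$ and put $x_E=\Delta_E\bar x$. Let $\bar Z_t=\Delta_E^{-1}Z_t$, and let $t^*$ be the first time at which $S_\Om(\bar Z_t)=\delta$.

{\em Step 1.} The process $\bar Z_t$ has generator $\ve^{-1}\A_E$. By \eqref{local:1}, up to time $t^*$ the drift of $F(\bar Z_t)$ is bounded by $C\beta^{2r}$, and its quadratic variation grows at a rate not exceeding $CE^{-1}\beta^{2r}$. By Doob's inequality,
\[
\mathbb E\sup_{t\le\min\{t_E,t^*\}}|F(\bar Z_t)-F(\bar x)|\le C\delta\kappa+C(\delta\kappa/E)^{1/2}=o(\delta).
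\]

{\em Step 2.} Since $\A\Phi\le C$ everywhere, the maximal inequality for supermartingales and the bounds on $\Phi$ show that
\[
\mathbb P\Big(\sup_{t\le t_E}H(Z_t)\ge H(x_E)+\frac{E\delta}3\Big)\le\big(\Phi(x_E)+Ct_E\big)e^{-\theta H(x_E)-\theta E\delta/3}.
\]
The right-hand side tends to zero, because $E^{1-\alpha}=o(E\delta)$.

{\em Step 3.} By \eqref{local:1}, between times $0$ and $t^*$ the function $H_E-F$ increases by at least $\delta-C\delta^2$. Steps 1 and 2 thus imply that $\mathbb P(t^*\le t_E)\to0$. Before time $t^*$ we have $H(Z_t)\ge cE$, and the first assertion follows.

Suppose that \eqref{rate} holds with an exponent $s>1/\sigma$, and choose $\sigma'\in\,]1/s,\sigma[$. Let $f$ be continuous, with values in $[0,1]$, equal to $1$ outside a compact set, and such that $\int f\,d\mu\le1/2$. We have just seen that $(T(t_E)f)(x_E)\to1$. On the other hand, the right-hand side of \eqref{rate} at $(t_E,x_E)$ is at most $C\exp(CE-cE^{s\sigma'})$, which tends to zero. This is a contradiction.
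\end{proof}

\section{The chain of rotors}\label{sect:rot}

In this section $n\ge3$, $x=(q,p)\in\T^n\times\R^n$, and $\A$ is given by \eqref{oper} with $\Lambda_0=\{1,n\}$, $\gamma_b,\tau_b>0$ and
\[
H(q,p)=1+\frac{|p|^2}2+\sum_{i=1}^{n-1}\big(1-\cos(q_{i+1}-q_i)\big).
\]
We put $\Lambda_l=\{l+1,n-l\}$ for $l\le r=\lceil n/2\rceil-1$.

\begin{theorem}\label{main:3}
Theorems \ref{thm:lyap}, \ref{main:1} and \ref{main:2} hold for the chain of rotors, with $\sigma=2r$.
\end{theorem}

There is one new feature. A bond transmits fast oscillations with the factor $\cos(q_{i+1}-q_i)$, which can vanish. The next lemma, proved in Appendix \ref{sect:tec}, shows that this does not matter on average.

\begin{lemma}\label{lem:rot}
Let $A(x)=\prod_{i=1}^{n-1}\cos^2(q_{i+1}-q_i)$. Then the function $\bar A=\int_0^1T(t)A\,dt$ has a positive infimum.
\end{lemma}

\begin{proof}[Proof of Theorem $\ref{main:3}$]
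{\em Step 1: the setting.} Lemma \ref{lem:petite} and Proposition \ref{prop:harris} remain true (see Appendix \ref{sect:tec}). We now define
\begin{gather*}
\eta=\ve=E^{-1/2},\qquad\Delta_E(q,p)=(q,E^{1/2}p),\qquad\omega=p,\\
J_\Om=\langle\Om,p\rangle-\tfrac12|\Om|^2,\qquad S_\Om=\tfrac12|p-\Om|^2 .
\end{gather*}
We keep the values of $m,a_*,K,\kappa,\lambda,\delta$ corresponding to $k=2$, and the definition $\beta=\ve^2\kappa^{-2}$. The components of $\omega$ and $\Om$ may now have either sign. Then $\ve^{4r}=E^{-\sigma}$, and \eqref{expo}, \eqref{scales}, the first bound in \eqref{convex} and Lemma \ref{lem:cover} are unchanged.

As local coordinates we take $y=\lambda^{-3}(p-\Om)$ and $\phi=q$, for slow and fast indices alike. Again $\{S_\Om\le3\delta\}\subset\U_1$, and \eqref{split}, \eqref{homol} and Lemma \ref{lem:nf} hold with the same proofs. The functions $\tilde q_i=q_i+O(\eta^{1/2})$ take values in $\T$, but brackets with them obey the same bounds as before. If $i$ is slow, then $e_i\in V$, so that $q_i$ is invariant. In this case we put $u_i=(1-\Pi)(\tilde q_i-q_i)$ and $\bar q_i=\tilde q_i-u_i$, which is invariant.

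{\em Step 2: the local estimates.} If $d=0$, we simply take $F=J_\Om$. Then \eqref{local:1} and \eqref{local:2} hold, because on $\U_1$
\[
\HH(F)=-\ve\sum_b\gamma_b(1-\theta\tau_b)\Om_b^2+O(\ve\lambda^3)\le-c\,\ve\kappa^2 .
\]

Let $d\ge1$. By symmetry we may assume that the index $d+1$ is fast. The indices $1,\ldots,d$ and $n-d+1,\ldots,n$ are slow. For slow $i$ with $u_i=O(t)$, the argument leading to \eqref{slow} gives
\[
X^2u_i=\ve^2(1-\Pi)\big(\sin(\tilde q_{i+1}-\tilde q_i)-\sin(\tilde q_i-\tilde q_{i-1})\big)+O(\lambda t+\rho),
\]
where the bonds which do not exist are omitted. If $i$ and $i+1$ are slow and $u_i,u_{i+1}=O(t)$, then
\[
(1-\Pi)\sin(\tilde q_{i+1}-\tilde q_i)=\cos(q_{i+1}-q_i)(u_{i+1}-u_i)+O(\eta^{1/2}t).
\]
For any bond, the left-hand side is $O(1)$. The induction in Step 2 of the proof of Lemma \ref{lem:depth} therefore gives $u_{(l)}=O(\beta^{d-l})$ for $l<d$, and \eqref{upper} follows.

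Put $\vartheta=q_{d+1}-q_d$. No non-zero multiple of $e_{d+1}-e_d$ is in $V$, whence $(1-\Pi)\sin(\tilde q_{d+1}-\tilde q_d)=\sin\vartheta+O(\eta^{1/2})$. In place of \eqref{lead} we thus find
\[
X^{2d}u_1=\ve^{2d}\sin\vartheta\prod_{i<d}\cos(q_{i+1}-q_i)+O(\lambda\beta^d),
\]
where the product is invariant. Multiply by $e^{-\ii\vartheta}$ and apply $\Pi$. Since $0<|\Om_{d+1}|\le3$ and $d\ge1$, we obtain as before
\[
\Pi(g_1^2)\ge c\,\ve^{4d}A-C\lambda\beta^{2d}\ge\ve^{4d}(cA-C\kappa).
\]
The derivation of \eqref{final} used only \eqref{upper}. It thus produces a function $F$ which satisfies \eqref{local:1} and, in place of \eqref{local:2},
\begin{equation}\label{rot:local}
\HH(F)\le-\ve^{4d+1}(cA-C\kappa).
\end{equation}
Here we have also used that $A\circ\Xi^{-1}=A+O(\eta^{1/2})$.

{\em Step 3: removing the factor $A$.} Let $d\ge1$, $\Psi=e^{\theta E(F+\delta)}\circ\Delta_E^{-1}$ and $\varrho=E\ve^{4d}=E^{1-2d}$. By \eqref{expo}, \eqref{local:1} and \eqref{rot:local}, there is $c_1>0$ such that
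\[
\A\Psi\le-\varrho(c_1A-C\kappa)\Psi,\qquad|\A\Psi|\le C\varrho\kappa^{-4d}\Psi,\qquad|D_{p_b}\Psi|\le C\varrho^{1/2}\kappa^{-2d}\Psi .
\]
Set $W=\int_0^1(1-t)T(t)A\,dt$. The noise is additive, and the drift of $Z_t$ has bounded derivatives of all orders. Hence $W$ is smooth, it is bounded together with its derivatives, and $\A W=\bar A-A$. The function $\Psi'=(1-c_1\varrho W)\Psi$ then satisfies
\[
\A\Psi'\le\varrho\big(-c_1\bar A+C\kappa+C\varrho^{1/2}\kappa^{-4d}\big)\Psi\le-cE^{1-\sigma}\Psi'
\]
for large $E$, by Lemma \ref{lem:rot}.

{\em Step 4: conclusion.} The proof of Theorem \ref{thm:lyap} applies with $\Psi'$ in place of $\Psi$ whenever $d\ge1$, since $\Psi'/\Psi\to1$ uniformly and $W$ has bounded derivatives. The proofs of Theorems \ref{main:1} and \ref{main:2} rely only on Theorem \ref{thm:lyap}, Lemma \ref{lem:petite} and \eqref{local:1}, and so they are unchanged.
\end{proof}

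\appendix
\section{Technical results}\label{sect:tec}

\begin{proof}[Proof of Lemma $\ref{lem:petite}$]
{\em Step 1.} Let $X_0$ be the first-order part of $\A$. Let $\mathscr V$ be the smallest $C^\infty$-module of vector fields which contains the fields $D_{p_b}$ and is closed under brackets, including brackets with $X_0$. If $D_{p_i}\in\mathscr V$, a bracket with $X_0$ shows that $D_{q_i}\in\mathscr V$. A second one shows that $\sum_j(D_{q_iq_j}H)D_{p_j}\in\mathscr V$.

Suppose that $\mathscr V$ contains all the coordinate fields of the layers up to $\Lambda_l$. Then it contains $\sum_{j\in\Lambda_{l+1}}M_{ji}D_{p_j}$ for every $i\in\Lambda_l$. By the rank condition, it contains $D_{p_j}$ for every $j\in\Lambda_{l+1}$. For rotors, we proceed from the left end and obtain $\cos(q_{i+1}-q_i)D_{p_{i+1}}\in\mathscr V$. A bracket with $D_{q_i}$ replaces the cosine by a sine, so that $D_{p_{i+1}}\in\mathscr V$.

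In both cases H\"ormander's condition follows by induction. Hence $P(t,x,\cdot)$ has a density which is jointly smooth for $t>0$ (see \cite{Ho,IK}), and the semigroup is strong Feller.

{\em Step 2.} Let $O$ be a non-empty open set. Following an idea of Hairer \cite{Ha}, we show that the closed set
\[
G=\{x:P(j,x,O)=0\mbox{ for all integers }j\ge1\}
\]
is empty. By the support theorem \cite{SV}, $G$ depends only on the associated control system, and thus not on the temperatures. We may therefore assume that they are all equal, so that the Gibbs measure is invariant.

The continuous function $P(1,\cdot,G)$ equals $1$ on $G$. By invariance, it vanishes almost everywhere outside $G$. As the state space is connected, this function is constant. If $G$ were not empty, it would have full measure. But this is impossible, because $P(1,\cdot,O)$ has a positive integral with respect to the Gibbs measure.

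{\em Step 3.} Choose non-empty open sets $O$ and $O'$ such that the density of $P(1,x,dy)$ is at least $c>0$ in $O\times O'$. The lemma holds with $\psi(x)=c\sum_{j\ge1}2^{-j}P(j,x,O)$ and with $\mu_0$ the Lebesgue measure on $O'$.
\end{proof}

\begin{proof}[Proof of Lemma $\ref{lem:cover}$]
Fix $\omega$ as in the statement. For $j=0,\ldots,n+1$, put $\kappa_j=K^{-n(4m)^j}$ and
\[
V_j={\rm span}\{\nu\in\Z^n:|\nu|\le K,\ |\langle\nu,\omega\rangle|\le2\kappa_j\}.
\]
These $n+2$ subspaces of $\R^n$ are nested, so that $V_j=V_{j+1}$ for some $j\le n$. We take $a=a_*(4m)^{j-n}$, for which $\kappa=\kappa_j\le K^{-n}$. Let $\Om$ be the orthogonal projection of $\omega$ on $V_j^\perp$.

The space $V_j$ has a basis of integer vectors $\nu$ with $|\nu|\le K$ and $|\langle\nu,\omega\rangle|\le2\kappa_{j+1}=2\kappa^{4m}$. Their Gram matrix has determinant at least $1$ and norm at most $nK^2$. Hence its inverse has norm at most $(nK^2)^{n-1}$, and, for large $E$,
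\[
|\omega-\Om|\le CK^{n-1}\kappa^{4m}\le\kappa^{2m}=\delta^2 .
\]
Let $\nu\in\Z^n$ with $|\nu|\le K$. If $\nu\in V_j$, then $\langle\nu,\Om\rangle=0$. Otherwise, $|\langle\nu,\Om\rangle|\ge2\kappa-K\delta^2\ge\kappa$. In particular, each $\Om_i$ is either zero or of modulus at least $\kappa$. Since $\Om_i\ge\omega_i-\delta^2$, it follows that $\Om_i\ge0$. So $\Om$ is $a$-admissible.

It remains to apply this construction to the points of an $E^{-1}$-net of the set of the $\omega$'s, and to observe that $E^{-1}\le\delta^2$.
\end{proof}

\begin{proof}[Proof of Lemma $\ref{lem:rot}$]
Suppose that $\bar A(x_j)\to0$, and drive all the processes starting at the points $x_j$ by the same Brownian motions. Along a subsequence, $\int_0^1A(Z^j_t)dt\to0$ almost surely.

Almost surely, neither $B_1$ nor $B_n$ agrees with a Lipschitz function on a subset of $[0,1]$ of positive measure. Indeed, for each $L$ the measure of $\{t\le1:|B_b(t+h)-B_b(t)|\le Lh\}$ has expectation at most $CL\sqrt h$, and so it tends to zero almost surely along $h=2^{-l}$. We fix a sample path with both properties.

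Let $v_i^j(t)$ be a lift to $\R$ of $q_{i+1}-q_i$ along $Z_t^j$. The forces are bounded. Hence, up to a term which is bounded uniformly in $j$ and $t\le1$, the derivative $\dot v_i^j$ is a constant or, if $i\in\{1,n-1\}$, a linear combination of $1$ and $e^{-\gamma_bt}$. Passing to a subsequence, each bond $i$ falls into one of the following two cases.
\begin{enumerate}[\rm(a)]
\item $\dot v_i^j=L_j(g+o(1))$ uniformly in $[0,1]$, where $L_j\to+\infty$ and $g$ is continuous with at most one zero. Then $v^j_i$ is asymptotically equidistributed modulo $2\pi$ on every interval. In particular, $\sin v_i^j$ tends weakly to $0$.
\item $\dot v_i^j$ is uniformly bounded. Then, modulo $2\pi$, $v_i^j$ converges in $C^1$ to a function $v_i$. If $i=1$ or $i=n-1$, then $\dot v_i$ is the sum of a Lipschitz function and a non-zero multiple of $B_1$ or $B_n$. Otherwise $\dot v_i$ is Lipschitz continuous and $\ddot v_i=s_{i+1}-2\sin v_i+s_{i-1}$, where $s_l$ is the weak limit of $\sin v_l^j$.
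\end{enumerate}
Since $\int_0^1A(Z^j_t)dt\to0$, some bond of type (b) satisfies $\cos v_i=0$ on a set $G$ of positive measure. Take the smallest such $i$. Then $\dot v_i=0$ almost everywhere in $G$. By our choice of the sample path, $1<i<n-1$.

Hence also $\ddot v_i=0$ almost everywhere in $G$. As $|\sin v_i|=1$ there and $|s_{i\pm1}|\le1$, this forces $|s_{i-1}|=1$ almost everywhere in $G$. So the bond $i-1$ is of type (b), and $\cos v_{i-1}=0$ on a set of positive measure. This contradicts the choice of $i$.
\end{proof}

\end{document}
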